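\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
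\newcommand{\ba}{\mathbf{a}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\mathrm{N}}

\begin{document}

\title{Mazur's conjecture for diagonal cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the theorem of Cornut and Vatsal for Gross--Kudla--Schoen cycles. Let $f$ and $g$ be weight-two newforms and let $\psi$ be a Hecke character of an imaginary quadratic field in which $p$ splits. Under explicit hypotheses that do not involve $p$, the diagonal cycle attached to $f\times g\times\theta_{\psi\chi}$ has non-zero $p$-adic Abel--Jacobi image for all but finitely many characters $\chi$ of the anticyclotomic $\ZZ_p$-extension. We deduce that, for suitable tame test vectors, the two signed classes of Alonso, B\"uy\"ukboduk, Cauchi and Lei are linearly independent over the Iwasawa algebra. This proves the non-triviality assertion of their signed main conjecture, and removes the non-vanishing hypothesis from their theorem on Selmer groups.
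\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be an imaginary quadratic field, with quadratic character $\eps$ and norm $\Nm$. Let $\Sigma$ be the set of primes that split in $K$, and fix $p\in\Sigma$. We embed $\overline\QQ$ in $\CC$ and in $\overline\QQ_\ell$ for every $\ell\in\Sigma$. We write $\ell=\fl\overline\fl$, where $\fl$ is the prime determined by the embedding.

An Euler system bounds a Selmer group only when it is non-zero. For Heegner points, non-triviality along the anticyclotomic tower was conjectured by Mazur \cite{Maz} and proved by Cornut \cite{Cor} and Vatsal \cite{Vat}. For generalized Heegner cycles, see \cite{Hs,Bur}.

Diagonal cycles give anticyclotomic Euler systems for the tensor product of two modular forms. They were constructed in \cite{ACR} when both forms are $p$-ordinary, and in \cite{ABCL} when only one is. The applications to main conjectures in both works assume that the bottom class is not torsion. When two of the three forms have complex multiplication by $K$, the triple product factors and one can appeal to results on $\GL_2$ over $K$; see \cite{CD}. The purpose of this article is to prove non-triviality when no such factorization is available.

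\subsection{Diagonal cycles in the anticyclotomic tower}\label{ss:classes}

Let $f$ and $g$ be weight-two newforms of levels $N_f$ and $N_g$. Let $\pi_f,\pi_g$ be their unitary automorphic representations, with central characters $\omega_f,\omega_g$. Let $\psi$ be a unitary Hecke character of $K$ with $\psi_\infty(z)=|z|/z$. Its automorphic induction $\pi(\psi)$ is generated by a weight-two newform $\theta_\psi$, of level $N_\psi$. We assume throughout that
\begin{itemize}
\item[(\textbf{SD})] $\omega_f\omega_g=\eps\cdot\psi|_{\bA^\times}$.
\end{itemize}

Let $X_U$ be the compactified modular curve of level $U$, and put $H_U=H^1_{\textup{\'et}}(X_{U,\overline\QQ},\overline\QQ_p)$. Then $\varinjlim H_U=\bigoplus_\pi\pi^\infty\otimes V_\pi$, where $\pi^\infty$ is the finite part of $\pi$ and $V_\pi$ is two-dimensional. The Hodge--Tate weights of $V_\pi$ are $0$ and $-1$, the cyclotomic character having weight $+1$. For an anticyclotomic character $\chi$ of finite order, put
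\[
V_\chi=\Hom(V_{\pi_f}\otimes V_{\pi_g},V_{\pi(\psi\chi)}).
\]
Since $p$ splits in $K$, the restriction of $V_\chi$ to $G_{\QQ_p}$ is a sum $V_\chi^+\oplus V_\chi^-$, with Hodge--Tate weights $(2,1,1,0)$ and $(1,0,0,-1)$.

On the cube of each geometric component of $X_U$, take the modified diagonal cycle of \cite{GS} based at a cusp. By the Manin--Drinfeld theorem, the Abel--Jacobi class of the sum of these cycles does not depend on the cusps. Poincar\'e duality turns it into an element of $H^1(\QQ,\Hom(H_U^{\otimes2},H_U))$. As $U$ varies, these elements define a $\GL_2(\bA^\infty)$-invariant map (cf.\ \cite{YZZ})
\[
\kappa_\chi:\ \pi_f^\infty\otimes\pi_g^\infty\otimes\pi(\psi\chi)^{\infty,\vee}\longrightarrow H^1(\QQ,V_\chi).
\]
We write $\kappa_\chi^-$ for its composite with $H^1(\QQ,V_\chi)\to H^1(\QQ_p,V_\chi^-)$.

\subsection{Main results}

\subsubsection{} Let $S$ be the set of primes that divide $2N_fN_gN_\psi$ and do not split in $K$. We consider two hypotheses.
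\begin{itemize}
\item[(\textbf{NT})] The form $g$ is not a twist of $f$, and at most one of $f,g$ has complex multiplication by $K$.
\item[(\textbf{NS})] For each $v\in S$, at least one of the following holds.
\begin{itemize}
\item[(a)] One of $\pi_{f,v},\pi_{g,v}$ is a principal series $\pi(\mu_1,\mu_2)$ with $\mu_1/\mu_2$ not of exact order two.
\item[(b)] One of them is special, and the other is not isomorphic to its twist by $\eps_v$.
\end{itemize}
\end{itemize}
If all prime factors of $N_fN_g$ split in $K$, then (\textbf{NS}) says that $a_v(f)$ and $a_v(g)$ do not both vanish at any of the finitely many $v\in S$.

\begin{lthm}[\S\ref{ss:proofA}]\label{thmA}
Assume \textup{(\textbf{NT})} and \textup{(\textbf{NS})}. Then $\kappa_\chi^-\neq0$, and hence $\kappa_\chi\ne0$, for all but finitely many finite-order characters $\chi$ of the anticyclotomic $\ZZ_p$-extension of $K$.
\end{lthm}

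There is no hypothesis on $f$ or $g$ at $p$. Either form may be ordinary, non-ordinary or ramified there.

\subsubsection{} Now take the setting of \cite{ABCL}. Thus $p$ is odd and prime to $N_fN_g$ and to the class number of $K$, the form $f$ is $p$-ordinary, and $g$ is not. There is a rank-four $G_K$-lattice $M$ whose anticyclotomic twists induce the $V_\chi$. If $\Lambda$ is the anticyclotomic Iwasawa algebra, \cite[Theorem C]{ABCL} provides signed classes
\[
z^\sharp,\ z^\flat\in H^1(K,M\otimes\Lambda),
\]
denoted there by $z_1^\sharp,z_1^\flat$. They depend on the maps used to project from level $N$ to the three forms, that is, on a vector in the prime-to-$p$ part of the triple product. We assume that it is a test vector:
\begin{itemize}
\item[(\textbf{TV})] For all but finitely many $\chi$, the invariant trilinear form away from $p$ does not vanish on this vector.
\end{itemize}
Some condition of this kind is needed, because the cycle class is zero whenever the trilinear form vanishes. Remark~\ref{rem:TV} gives explicit vectors satisfying (\textbf{TV}) when $\gcd(N_f,N_g,N_\psi)=1$.

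\begin{lthm}[\S\ref{ss:proofB}]\label{thmB}
Assume \textup{(\textbf{NT})}, \textup{(\textbf{NS})}, \textup{(\textbf{TV})} and the hypotheses $(\mathbf H^0)$ and $(\mathbf H^0_-)$ of \cite{ABCL}. Then the localizations of $z^\sharp$ and $z^\flat$ at $\overline\fp$ are linearly independent over $\Lambda$. In particular, neither class is $\Lambda$-torsion.
\end{lthm}

This is the non-triviality assertion of the signed main conjecture of \cite{ABCL}. It holds for every non-ordinary value of $a_p(g)$. Combining it with \cite[Theorem D]{ABCL} gives the following, in the notation of that paper.

\begin{lthm}[\S\ref{ss:proofC}]\label{thmC}
Assume \textup{(\textbf{NS})}, \textup{(\textbf{TV})}, $a_p(g)=0$, and the hypotheses $(\mathbf H^0_-)$ and $(\mathbf{BI})$ of \cite{ABCL}. For both $\bullet=\sharp$ and $\bullet=\flat$, the $\Lambda$-modules $H^1_{\bullet,\bullet}(K[p^\infty],M)$ and $X_{\bullet,\bullet}(K[p^\infty],A)$ have rank one, and
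\[
\mathrm{char}_\Lambda\big(X_{\bullet,\bullet}(K[p^\infty],A)_{\rm tors}\big)\supseteq
\mathrm{char}_\Lambda\big(H^1_{\bullet,\bullet}(K[p^\infty],M)/\Lambda z^\bullet\big)^2\neq0 .
\]
\end{lthm}

Theorem~\ref{thmC} inherits from \cite{ABCL} its reliance on the preprint \cite{JNS}. Theorems~\ref{thmA} and~\ref{thmB} do not use it. We do not prove the opposite inclusion, and our method does not apply to compact Shimura curves.

As an example, let $K=\QQ(\sqrt{-7})$, and let $f$, $g$ and $\theta_\psi$ correspond to the elliptic curves 37a, 11a and 49a. Then $S=\{7\}$ and $a_7(g)=-2$, so Theorem~\ref{thmA} applies at every split prime. At $p=29$, the form $f$ is ordinary and $a_p(g)=0$.

\subsubsection{} The proof of Theorem~\ref{thmA} has three steps. Suppose that it fails.

First, a triple product $p$-adic $L$-function vanishes identically (\S\ref{sec:AJ}). So do the complex periods that it interpolates, in which the CM form has large weight.

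Second, infinitely many of these periods are also interpolated by an $\ell$-adic $L$-function, for every other split prime $\ell$. The vanishing therefore spreads from prime to prime. It reaches all anticyclotomic twists of positive weight that are trivial at the non-split primes (\S\ref{sec:prop}).

Third, this family is large enough to be summed (\S\ref{sec:seed}). The sum is an integral of $f\cdot g$ against a binary theta series, which is a sum of products $\theta_1\theta_2$ of unary theta series. We regroup the integrand as $(f\overline\theta_1)(g\overline\theta_2)$ and expand in half-integral weight. The continuous spectrum contributes products of adjoint $L$-functions of $f$ and $g$, and we show that these cannot cancel.

\subsubsection{} Several of these ideas have precedents. Greenberg \cite{Gre} used a $p$-adic $L$-function to pass between large conductor and large weight. The first step is a weak form of the $p$-adic Gross--Zagier formulae of Darmon--Rotger \cite{DR14,DR17}, Bertolini--Seveso--Venerucci \cite{BSV} and Marannino \cite{Mar}; we include a short proof that allows arbitrary ramification at $p$. Expanding one period in two ways is the method of \cite{Rez,MV}, and Nelson \cite{Nel} applied it to products with unary theta series. Jiang and Zhang \cite{JZ} found a non-vanishing twist for cusp forms on $\mathrm U(4)$, but without the local control on the character that we need. A different criterion for the non-vanishing of diagonal classes, using semistable reduction, is given in \cite{SS}.

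\section{Triple product periods in anticyclotomic families}\label{sec:prop}

We write $\bn(b)=\left(\begin{smallmatrix}1&b\\&1\end{smallmatrix}\right)$, $\ba(y)=\left(\begin{smallmatrix}y&\\&1\end{smallmatrix}\right)$ and $\bmm(x)=\left(\begin{smallmatrix}x&\\&x^{-1}\end{smallmatrix}\right)$. We let $\mathbf N$ be the group of the $\bn(b)$ and $Z$ the centre of $\GL_2$. All local components of the cusp forms that we consider are tempered.

\subsection{Anticyclotomic characters}

Let $T$ be the norm-one torus of $K$. We view characters of $T(\bA)/T(\QQ)$ as Hecke characters through $x\mapsto x/\overline x$. For $\ell\in\Sigma$, the prime $\fl$ identifies $T(\QQ_\ell)$ with $\QQ_\ell^\times$. Consider the compact group
\[
\cC=T(\QQ)\Big\backslash\Big(T(\RR)\times{\prod_{\ell\in\Sigma}}'\QQ_\ell^\times\Big)
\]
and its character group $\fX$. Thus $\fX$ consists of the anticyclotomic characters that are trivial at every non-split prime. Define $j=j(\chi)\in\ZZ$ by $\chi(t)=t^{-j}$ on $T(\RR)$. If $j\ge0$, then $\pi(\psi\chi)$ has weight $2j+2$. For a subset $\mathfrak Y\subset\fX$, let $\mathfrak Y^+$ be the set of its elements with $j\geq1$.

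For $\ell\in\Sigma$, let $\Gamma_\ell\simeq\ZZ_\ell$ be the maximal torsion-free quotient of $\cC/T(\RR)\prod_{\ell'\ne\ell}\ZZ_{\ell'}^\times$. It is the Galois group of the anticyclotomic $\ZZ_\ell$-extension. The map $\ZZ_\ell^\times\to\Gamma_\ell$ has open image, and its kernel is the torsion subgroup. The $\ell$-adic avatar of $\chi\in\fX$ is $\hat\chi(t)=\chi(t)t_\infty^{j}\cdot t_\ell^{-j}$. Let $\fX_\ell$ be the subgroup of characters whose avatar factors through $\Gamma_\ell$. We have $j(\fX_\ell)=\ZZ$, because the character $u\mapsto u^{-1}$ of $1+2\ell\ZZ_\ell$ extends to $\Gamma_\ell$.

\begin{lemma}\label{lem:generate}
For each $\ell\in\Sigma$, the set $(\fX_p\cap\fX_\ell)^+$ is non-empty. The subgroups $\fX_\ell$ generate $\fX$.
\end{lemma}

\begin{proof}
A sufficiently divisible power of any element of $\fX^+$ lies in $\fX_p\cap\fX_\ell$.

For the second assertion, let $A\subset\cC$ be the common kernel of the $\fX_\ell$. By Pontryagin duality, it suffices to show that $A=1$. Let $\cC^0$ be the image of $T(\RR)\times\prod\ZZ_\ell^\times$. It has finite index in $\cC$.

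Suppose first that $c=(z,(u_\ell))$ lies in $A\cap\cC^0$. All finite-order characters of $\Gamma_\ell$ kill $c$. So $c$ has trivial image in $\Gamma_\ell$, and $u_\ell$ is a root of unity. For $\chi\in\fX_\ell$ with $j(\chi)=1$, the equalities $\chi(c)=\hat\chi(c)=1$ give $z=u_\ell$ in $\overline\QQ$. Thus $z$ is a root of unity that lies in $\QQ_\ell$ for all split $\ell$, and so $z\in K$. Then $c$ is the image of $z\in T(\QQ)$, which is trivial.

It follows that $A$ is finite. Suppose that $c\in A$ has prime order $n$. Lift it to $t$, so that $t^n=\gamma\in T(\QQ)$. Then $\gamma$ is an $n$-th power at every split prime of $K$. These primes have density one, so Chebotarev's theorem gives $\gamma=\gamma_0^n$ with $\gamma_0\in K^\times$. Since $\Nm\gamma_0>0$, we have $\gamma_0\in T(\QQ)$. All components of $t/\gamma_0$ are roots of unity. Hence $c\in A\cap\cC^0$, a contradiction.
\end{proof}

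\subsection{A local lemma}

\begin{lemma}\label{lem:kirillov}
Let $\pi_1,\pi_2,\pi_3$ be irreducible tempered representations of $\GL_2(\QQ_\ell)$, and let $\beta:\pi_1\otimes\pi_2\to\pi_3$ be a non-zero equivariant map. Let $\lambda$ be a non-zero linear form on $\pi_3$ such that $\lambda(\bn(b)\ba(y)v)=|y|^{1/2}\eta(y)\lambda(v)$, with $\eta$ unitary and unramified. Then, in the Kirillov models,
\[
\lambda\beta(1_{\ZZ_\ell^\times}\otimes1_{\ZZ_\ell^\times})\ne0 .
\]
\end{lemma}

\begin{proof}
Let $\mathscr S=C_c^\infty(\QQ_\ell^\times)$. By equivariance, the restriction of $\lambda\beta$ to $\mathscr S\otimes\mathscr S$ has the form
\[
\phi_1\otimes\phi_2\longmapsto c\int\phi_1(y)\phi_2(-y)|y|^{-1/2}\eta(y)^{-1}\,d^\times y .
\]
We must show that $c\ne0$. The quotient $\pi_i/\mathscr S$ is the Jacquet module, and $\mathscr S$ has no non-zero $\mathbf N$-coinvariants. So if $c=0$, the non-zero form $\lambda\beta$ factors through the tensor product of the two Jacquet modules. By temperedness, the eigenvalues of $\ba(\ell)$ on that space have absolute value at most $\ell^{-1}$. But its eigenvalue on $\lambda\beta$ has absolute value $\ell^{-1/2}$.
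\end{proof}

\subsection{CM Hida families}\label{ss:hida}

For $\chi\in\fX^+$, take the Rankin--Cohen bracket of order $j(\chi)-1$ and project it to $\pi(\psi\chi)$. This defines an equivariant map
\[
\cP_\chi:\ \pi_f^\infty\otimes\pi_g^\infty\longrightarrow\pi(\psi\chi)^\infty .
\]
By a \emph{twist} of $(\pi_f,\pi_g,\psi)$ we mean a triple $(\pi_f\otimes\xi_1,\pi_g\otimes\xi_2,\psi\cdot(\xi_1\xi_2\circ\Nm))$, where the $\xi_i$ are Dirichlet characters. Twisting does not affect the vanishing of $\cP_\chi$.

\subsubsection{} Fix $\ell\in\Sigma$ and put $\Lambda_\ell=\cO[[\Gamma_\ell]]$, where $\cO$ is the ring of integers of a large finite extension of $\QQ_\ell$. Let $\nu$ be the Dirichlet character of $\ell$-power conductor for which $\psi\cdot(\nu\circ\Nm)$ is unramified at $\overline\fl$. For $\chi\in\fX_\ell$ with $j=j(\chi)\ge0$, define a Dirichlet character $\nu_\chi$ by
\[
\nu(u)\hat\chi(u)^{-1}=\nu_\chi(u)u^j\qquad(u\in\ZZ_\ell^\times).
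\]
Then $\psi\chi\cdot(\nu_\chi\circ\Nm)$ is unramified at $\overline\fl$, and $\pi(\psi\chi)\otimes\nu_\chi$ contains an ordinary $\ell$-stabilized newform $h_\chi$. These forms are the specializations of a CM Hida family over $\Lambda_\ell$.

Let $F_1\in\pi_f$ and $F_2\in\pi_g$ be weight-two forms on $\Gamma_1(N\ell^r)$. Here $N\ge5$ is prime to $\ell$ and divisible by the tame level of the family. Write $d=q\,d/dq$, and put
\[
F_{1,\chi}=\sum_{\ell\nmid n}\nu_\chi(n)a_n(F_1)q^n,\qquad\text{so that}\qquad
d^{j-1}F_{1,\chi}=\sum_{\ell\nmid n}\nu(n)\hat\chi(n)^{-1}n^{-1}a_n(F_1)q^n .
\]
In the last sum, $n$ is viewed in $\ZZ_\ell^\times$. Let $e$ be the ordinary projector. The forms $e(d^{j-1}F_{1,\chi}\cdot F_2)$ are the specializations of an ordinary $\Lambda_\ell$-adic cusp form \cite{Hi88}. By (\textbf{SD}), they have the same weight and character as $h_\chi$. Let $\cL_\chi(F_1,F_2)$ be the $h_\chi$-isotypic component of $e(d^{j-1}F_{1,\chi}\cdot F_2)$.

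\begin{lemma}\label{lem:interp}
\begin{itemize}
\item[i)] Among the $\chi\in\fX_\ell$ with $j(\chi)\ge0$, the form $\cL_\chi(F_1,F_2)$ vanishes either for all $\chi$ or for only finitely many.
\item[ii)] Let $\chi\in\fX_\ell^+$. If $\cP_\chi=0$, then $\cL_\chi(F_1,F_2)=0$. If $\cP_\chi\ne0$, then after a twist by characters of conductor prime to $\ell$, there are $F_1,F_2$ with $\cL_\chi(F_1,F_2)\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
i) We use two theorems of Hida \cite{Hi86} (see \cite{GK} for $\ell=2$). The ordinary $\Lambda_\ell$-adic cusp forms of tame level $N$ form a finite module, which specializes to the classical ordinary forms in weights at least two. Moreover, only one $\Lambda_\ell$-adic system of prime-to-$N$ eigenvalues passes through a given classical one. Hence the projector onto the CM family, defined over the fraction field of $\Lambda_\ell$, is regular at each $\chi$ and specializes there to the $h_\chi$-isotypic projector. The assertion follows because a non-zero element of $\Lambda_\ell$ has finitely many zeros.

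ii) Since $ed=0$, we have $e(d^aF\cdot d^bF')=(-1)^be(d^{a+b}F\cdot F')$. The coefficients of the Rankin--Cohen bracket alternate in sign. So $\cL_\chi(F_1,F_2)$ is a non-zero multiple of $e\cP'_\chi(F_{1,\chi}\otimes F_2)$, where $\cP'_\chi$ is the twist of $\cP_\chi$ by $(\nu_\chi,1)$. This proves the first claim.

Suppose that $\cP_\chi\ne0$. Choose vectors $v_1,v_2$ away from $\ell$ on which $\cP_\chi$ does not vanish identically. We may take them to be eigenvectors for the $\ba(u)$ with $u$ a unit. After translating both by $\ba(1/m)$ for a suitable integer $m$, they are fixed by the $\bn(b)$ with $b$ integral. After a twist, they are also fixed by the $\ba(u)$. They then have level $\Gamma_1(N)$ for some $N$. Put $F_i=v_i\otimes1_{\ZZ_\ell^\times}$.

We apply Lemma~\ref{lem:kirillov} to the map induced by $\cP'_\chi$ at $\ell$, taking for $\eta$ the component of $\psi\chi\cdot(\nu_\chi\circ\Nm)$ at $\overline\fl$. The corresponding $\lambda$ is an eigenvector of $U_\ell$ with the unit eigenvalue, so $\lambda e=\lambda$. The lemma gives $e\cP'_\chi(F_{1,\chi}\otimes F_2)\ne0$.
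\end{proof}

\subsection{Changing the prime}

\begin{proposition}\label{prop:spread}
If $\cP_\chi=0$ for all $\chi\in\fX_p^+$, then $\cP_\chi=0$ for all $\chi\in\fX^+$.
\end{proposition}

\begin{proof}
Consider a coset $\chi_0\fX_\ell$. We may choose its representative with $j(\chi_0)=0$. Apply Lemma~\ref{lem:interp} to $(\pi_f,\pi_g,\psi\chi_0)$ and to its twists. It shows that if $\cP_\chi$ vanishes for infinitely many $\chi\in(\chi_0\fX_\ell)^+$, then it vanishes for all of them.

Now let $\mathfrak Y\supset\fX_p$ be a subgroup such that $\cP_\chi=0$ on $\mathfrak Y^+$. Let $\ell\in\Sigma$, and choose $\chi_1\in(\fX_p\cap\fX_\ell)^+$. For any $\chi_0\in\mathfrak Y$ and all large $n$, the character $\chi_0\chi_1^n$ lies in $\mathfrak Y^+\cap\chi_0\fX_\ell$. Hence $\cP_\chi=0$ on $(\mathfrak Y\fX_\ell)^+$. We conclude by induction and Lemma~\ref{lem:generate}.
\end{proof}

\section{A non-zero period in weight four}\label{sec:seed}

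The goal of this section is the following result.

\begin{theorem}\label{thm:seed}
Assume \textup{(\textbf{NT})} and \textup{(\textbf{NS})}. There exists $\chi\in\fX$ with $j(\chi)=1$ and $\cP_\chi\neq0$.
\end{theorem}

We suppose until the end of the section that $\cP_\chi=0$ whenever $j(\chi)=1$. Equivalently, the product of any holomorphic weight-two forms in $\pi_f$ and $\pi_g$ is orthogonal to each such $\pi(\psi\chi)$.

\subsection{Summing over characters}

Let $G=\mathrm{SL}_2$, let $\widetilde G$ be its metaplectic cover, and let $\mathbf K$ be the standard maximal compact subgroup of $G(\bA)$. Let $\mathbf e$ be the character of $\bA/\QQ$ with $\mathbf e_\infty(x)=e^{2\pi ix}$. Write $K=\QQ(\delta)$ with $\delta^2=-D$ and $D$ a square-free integer. Then $\Nm(x+y\delta)=x^2+Dy^2$.

The Weil representation $\omega$ of $G(\bA)$ on $\mathcal S(\bA_K)$ satisfies
\[
\omega(\bn(b))\phi(\alpha)=\mathbf e(b\Nm\alpha)\phi(\alpha),\qquad\omega(\bmm(x))\phi(\alpha)=\eps(x)|x|\phi(x\alpha).
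\]
It is the tensor product of the Weil representations $\omega_1$ and $\omega_2$ of $\widetilde G(\bA)$ attached to $x^2$ and $Dy^2$. Put $\theta_\phi(h)=\sum_{\alpha\in K}\omega(h)\phi(\alpha)$. For $m=F_1\otimes F_2\otimes\overline\phi$ in $\pi_f\otimes\pi_g\otimes\overline\omega$, define
\[
\Phi(m)=\int_{G(\QQ)\backslash G(\bA)}F_1(h)F_2(h)\overline{\theta_\phi(h)}\,dh .
\]

For $t\in\bA_K^\times$, put $d_t=\ba(\Nm t)$ and $\phi_t(\alpha)=|\Nm t|^{1/2}\phi(t\alpha)$. Then $(\omega(h)\phi)_t=\omega(d_thd_t^{-1})\phi_t$. Define
\[
\sigma_tm=\pi_f(d_t)F_1\otimes\pi_g(d_t)F_2\otimes\overline{\psi(t)\phi_t}.
\]
The function $t\mapsto\Phi(\sigma_tm)$ is invariant under $K^\times$, as one sees by conjugating $h$ by $d_t$. It is invariant under $\bA^\times$ by (\textbf{SD}), since $d_x=x\bmm(x)$.

We call $m=\otimes m_v$ \emph{admissible} if its components at the non-split places are as follows.
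\begin{itemize}
\item At $\infty$, the first two vectors are holomorphic of weight two, and $\phi_\infty(\alpha)=\alpha^3e^{-2\pi\Nm\alpha}$.
\item At an inert prime $v\notin S$, the first two vectors are spherical, and $\phi_v=1_{\cO_{K,v}}$.
\item At $v\in S$, we have $m_v=\int_{R_v}\sigma_tm_v^\circ\,dt$ for some $m_v^\circ$. Here $R_v=\cO_{K,v}^\times$ if $v$ is inert, and $R_v=\cO_{K,v}^\times\cup\varpi\cO_{K,v}^\times$ if $v$ is ramified, with $\varpi$ a uniformizer of $K_v$.
\end{itemize}
There is no condition at the split primes.

\begin{lemma}\label{lem:Phi}
We have $\Phi(m)=0$ for every admissible $m$.
\end{lemma}

\begin{proof}
By admissibility, $t\mapsto\Phi(\sigma_tm)$ is a function on $\cC$ whose Fourier expansion involves only characters with $j(\chi)=1$. Let $G^+\subset\GL_2$ be the subgroup of elements whose determinant is a norm from $K$. The coefficient of $\chi$ is a constant multiple of
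\[
\int_{Z(\bA)G^+(\QQ)\backslash G^+(\bA)}F_1F_2\overline{\Theta},\qquad\text{where}\quad
\Theta(hd_t)=\int_{K^1\backslash\bA_K^1}\psi\chi(tu)\,\theta_{\phi_{tu}}(h)\,du .
\]
Here the superscript $1$ denotes elements of relative norm one. Extend $\Theta$ by zero to $\GL_2(\QQ)\backslash\GL_2(\bA)$. It is then a theta lift of $\psi\chi$ and belongs to $\pi(\psi\chi)$; see \cite{JL,HK}. So every coefficient vanishes.
\end{proof}

\subsection{The continuous spectrum}

We realize $\pi_{f,v}$ and $\pi_{g,v}$ in their Whittaker models for $\mathbf e_v$. For $m_v=W_1\otimes W_2\otimes\overline\phi$ and a unitary character $\mu$ of $\QQ_v^\times$, put
\begin{equation}\label{eq:J}
J_v(\mu,m_v)=\int_{\mathbf K_v}\iint W_1(\bmm(x)k)\,W_2(\ba(D)\bmm(y)k)\,\overline{\omega(k)\phi(x+y\delta)}\;
\frac{\mu(x/y)\eps(y)}{|xy|^{1/2}}\,d^\times x\,d^\times y\,dk .
\end{equation}
By temperedness, $W_i(\bmm(x)k)=O(|x|^{1-\epsilon})$ near $0$. So the integral converges absolutely, and $J_v(\mu|\cdot|^s,m_v)$ is holomorphic for $|\mathrm{Re}\,s|<1/2$.

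Let $\mu=\xi|\cdot|^{it}$, where $\xi$ is a Dirichlet character and $t>0$. Let $R\supset S\cup\{\infty\}$ be a finite set of places outside which $\xi$ is unramified and $m_v$ is the normalized spherical vector. Put
\begin{equation}\label{eq:Phimu}
\Phi_\mu(m)=\frac{L^R(\frac12,\Ad\,\pi_f\otimes\mu)\,L^R(\frac12,\Ad\,\pi_g\otimes\eps\mu^{-1})}{L^R(1,\mu^2)\,L^R(1,\mu^{-2})}\prod_{v\in R}J_v(\mu_v,m_v).
\end{equation}

\begin{proposition}\label{prop:cancel}
For every admissible $m$ and every such $\mu$, we have $\Phi_\mu(m)+\Phi_{\mu\eps}(m)=0$.
\end{proposition}

\begin{proof}
Write $m$ as a finite sum of tensors in which $\phi=\phi_1\otimes\phi_2$. For each of them, put $A_i=F_i\overline{\theta_{\phi_i}}$, where $\theta_{\phi_i}$ is the theta series for $\omega_i$. These are rapidly decreasing genuine functions on $G(\QQ)\backslash\widetilde G(\bA)$, and $\Phi(m)=\sum\int A_1A_2$.

We first compute the continuous part of this pairing. Let $W_1$ be the Whittaker function of $F_1$. The constant term of $A_1$ is
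\[
\sum_{x\in\QQ^\times}W_1(\bmm(x)h)\,\overline{\omega_1(h)\phi_1(x)} .
\]
We parametrize genuine characters of the diagonal torus by means of the Weil index of $\omega_1$. The Mellin transform of the constant term then unfolds to Shimura's integral \cite{Shi,GJ}
\begin{equation}\label{eq:shimura}
\cA_1(\mu)(h)=\int_{\bA^\times}W_1(\bmm(x)h)\,\overline{\omega_1(h)\phi_1(x)}\,\mu(x)|x|^{-1/2}\,d^\times x .
\end{equation}
It converges for $\mathrm{Re}\,\mu\gg0$ and has meromorphic continuation. At an unramified prime $v$, let $a,b$ be the Satake parameters of $\pi_f$, and put $X=\mu_v(v)v^{-1/2}$. The local factor is
\[
\sum_{n\ge0}\frac{a^{2n+1}-b^{2n+1}}{(a-b)(ab)^n}X^n=\frac{L_v(\frac12,\Ad\,\pi_f\otimes\mu)}{L_v(1,\mu^2)} .
\]
Define $\cA_2$ in the same way, using $\omega_2$ and $W_2(\ba(D)\,\cdot\,)$. The product of the two Weil indices is $\eps$. So $\cA_1(\mu)$ and $\cA_2(\eps\mu^{-1})$ lie in dual principal series, and
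\[
\sum\int_{\mathbf K}\cA_1(\mu)(k)\,\cA_2(\eps\mu^{-1})(k)\,dk=\Phi_\mu(m).
\]
The Plancherel formula for $\widetilde G$ \cite{GSa,MW} gives
\begin{equation}\label{eq:planch}
\Phi(m)=\Phi_{\rm disc}(m)+c\sum_\xi\int_0^\infty\Phi_{\xi|\cdot|^{it}}(m)\,dt .
\end{equation}
Here $c\neq0$, the first term comes from the discrete spectrum, and finitely many $\xi$ contribute.

Next we separate the terms. Let $\ell$ run over the odd split primes at which $m$ is spherical. The genuine spherical Hecke algebra at $\ell$ has a self-adjoint generator $\mathcal T_\ell$ that acts on $\cA_1(\mu)$ by $\mu_\ell(\ell)+\mu_\ell(\ell)^{-1}$. By the spectral theorem, there is a complex measure $\rho$ on a product of compact intervals such that
\[
\int P\,d\rho=\sum\int(P(\mathcal T)A_1)\,A_2
\]
for all polynomials $P$. The right side is $\Phi(m')$, where $m'$ differs from $m$ only at split primes. It vanishes by Lemma~\ref{lem:Phi}. Hence $\rho=0$.

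The discrete spectrum contributes an atomic measure to $\rho$. The rest of $\rho$ is the image of the measure $c\,\Phi_\mu(m)\,dt$ of \eqref{eq:planch} under the continuous map
\[
\mu\longmapsto\big(\mu_\ell(\ell)+\mu_\ell(\ell)^{-1}\big)_\ell .
\]
Suppose that $\mu$ and $\mu'$ have the same image. The split primes have density one in $K$, so a comparison of poles of Hecke $L$-functions gives $\mu'\circ\Nm=(\mu\circ\Nm)^{\pm1}$. Since $t,t'>0$, this means that $\mu'\in\{\mu,\mu\eps\}$. In particular, the second part of $\rho$ has no atoms, and so it vanishes by itself. Therefore $\Phi_\mu(m)+\Phi_{\mu\eps}(m)=0$ for almost all $t$, and by continuity for all $t$.
\end{proof}

\subsection{The local integrals}

\begin{lemma}\label{lem:split}
Let $\ell\in\Sigma$ and let $\mu$ be a unitary character of $\QQ_\ell^\times$. There is an $m_\ell$ such that $J_\ell(\mu|\cdot|^s,m_\ell)$ is not identically zero.
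\end{lemma}

\begin{proof}
After an unramified unitary twist of $\mu$, the two principal series are irreducible \cite{GSa}. The local form of \eqref{eq:shimura} is equivariant. It is non-zero, as one sees by taking $W_1(1)\ne0$ and $\phi_1$ supported near $1$. Hence it is surjective, and the same holds for $\cA_2$. Finally, $J_\ell$ is the composite of these two maps with a perfect pairing.
\end{proof}

\begin{lemma}\label{lem:nonsplit}
Let $v\in S\cup\{\infty\}$. There are an $m_v$ of the admissible shape and a unitary character $\mu$ of $\QQ_v^\times$ such that $J_v(\mu,m_v)\ne0$.
\end{lemma}

\begin{proof}
Substituting $y=rx$ in \eqref{eq:J} gives
\[
J_v(\mu,m_v)=\int O(r,m_v)\,\eps\mu^{-1}(r)|r|^{-1/2}\,d^\times r,
\]
where
\[
O(r,W_1\otimes W_2\otimes\overline\phi)=\int_{\mathbf N\backslash G}W_1(h)\,W_2(\ba(D)\bmm(r)h)\,\overline{\omega(h)\phi(1+r\delta)}\,dh .
\]
By Mellin inversion, it suffices to make $O(r,m_v)$ non-zero on a non-empty open set.

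If $v=\infty$, then $W_i(\ba(y))=ye^{-2\pi y}$ for $y>0$, and the integrand is $\mathrm{SO}(2)$-invariant. So $O(r,m_\infty)$ is a non-zero multiple of
\[
r^2(1-r\delta)^3\int_0^\infty x^6e^{-4\pi(1+Dr^2)x^2}\,d^\times x\ne0 .
\]

Let $v\in S$, and take $m_v^\circ=W_1\otimes W_2\otimes\overline\phi$. Define
\[
W_3(hd_t)=\int_{K_v^1}\psi(tu)\,\big(\omega(h)\phi_{tu}\big)(1)\,du
\]
on $G^+$, and extend it by zero to $\GL_2(\QQ_v)$. This is a Whittaker function of $\pi(\psi_v)$. As $\phi$ varies, these functions form a representation of $G^+$ that induces the irreducible representation $\pi(\psi_v)$ \cite[\S\S1, 4]{JL}. We can choose $\phi$ with $W_3(1)\ne0$.

If we evaluate the integrand at $\alpha\in K_v^\times$ instead of $1$, we obtain $\psi(\alpha)^{-1}|\Nm\alpha|^{-1/2}W_3(d_\alpha hd_t)$. Hence $O(r,m_v)$ is a non-zero multiple of $I(Dr^2)$, where
\[
I(b)=\int_{Z\mathbf N\backslash\GL_2}W_1(h)\,W_2(\ba(b)h)\,\overline{W_3(\ba(1+b)h)}\,dh .
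\]
The substitution $h\mapsto\ba(b)^{-1}h$ exchanges the roles of $W_1$ and $W_2$ and replaces $b$ by $1/b$. We may thus assume that $\pi_{g,v}$ is the representation singled out in (\textbf{NS}).

Write $h=\ba(y)k$ with $k\in\GL_2(\ZZ_v)$. On the support of $W_1$, the quantity $|y|$ is bounded. So for small $b$ we may omit $\ba(1+b)$ and replace $W_2$ by its expansion at $0$.

In case (a), this expansion is
\[
W_2(\ba(y)k)=
\begin{cases}
|y|^{1/2}\big(\mu_1(y)\varphi_1(k)+\mu_2(y)\varphi_2(k)\big)&\text{if }\mu_1\ne\mu_2,\\
|y|^{1/2}\mu_1(y)\big(\ord(y)\varphi_1(k)+\varphi_2(k)\big)&\text{if }\mu_1=\mu_2 .
\end{cases}
\]
The map $W_2\mapsto\varphi_1$ is an isomorphism onto the induced model of $\pi(\mu_1,\mu_2)$. Accordingly, $|b|^{-1/2}I(b)$ equals $\mu_1(b)Z_1+\mu_2(b)Z_2$ or $\mu_1(b)(\ord(b)Z_1+Z_2)$, where $Z_2$ is a constant and
\[
Z_1=\int\varphi_1(k)\,\Xi(k)\,dk,\qquad
\Xi(h)=\int W_1(\ba(y)h)\,\overline{W_3(\ba(y)h)}\,\mu_1(y)|y|^{-1/2}\,d^\times y .
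\]
Choose $W_1$ with Kirillov function concentrated near $1$, so that $\Xi(1)\ne0$. Then choose $\varphi_1=\overline\Xi$ on $\GL_2(\ZZ_v)$, so that $Z_1\ne0$. By (a), either $\mu_1=\mu_2$ or $\mu_1^2\ne\mu_2^2$. So the two functions of $b$ remain linearly independent on small elements of a square class. It follows that $I(Dr^2)\neq0$ on a non-empty open set.

In case (b), write $\pi_{g,v}=\mathrm{St}\otimes\mu_1$. The expansion is $|y|\mu_1(y)\varphi_1(k)$, where $\varphi_1$ runs through the subrepresentation $\mathrm{St}\otimes\mu_1$ of $\mathrm{Ind}(\mu_1|\cdot|^{1/2},\mu_1|\cdot|^{-1/2})$. Thus $I(b)=|b|\mu_1(b)Z_1$, where $\Xi$ is now defined without the factor $|y|^{-1/2}$. Suppose that $Z_1=0$ for all choices. Then $\Xi$ is always a multiple of $\mu_1^{-1}\circ\det$. So $(W_1,W_3)\mapsto\Xi(1)$ is a non-zero $G^+$-invariant sesquilinear pairing, after twisting $\pi_{f,v}$ by $\mu_1$. Frobenius reciprocity gives $\pi_{f,v}\otimes\mu_1\simeq\pi(\psi_v)$. Then $\pi_{f,v}\simeq\pi_{f,v}\otimes\eps_v$, contrary to (b).
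\end{proof}

\subsection{Proof of Theorem~\ref{thm:seed}}

\subsubsection{} We claim that there is an inert prime $v_0\notin S$ with $|a_{v_0}(f)|\ne|a_{v_0}(g)|$. Let $A_f,A_g$ be the three-dimensional adjoint Galois representations. Their Frobenius traces are $|a_v|^2/v-1$. If the claim fails, Chebotarev's theorem gives
\[
A_f\oplus(A_g\otimes\eps)\simeq(A_f\otimes\eps)\oplus A_g .
\]
If one of the forms, say $f$, has no complex multiplication, then $A_f$ is irreducible. It differs from $A_f\otimes\eps$ by its determinant, so $A_f\simeq A_g$. Otherwise $A_f=\eps_f\oplus I_f$ and $A_g=\eps_g\oplus I_g$, with $I_f,I_g$ irreducible of dimension two. We then find that $\eps_f=\eps_g$, and that either $I_f\simeq I_g$ or both are induced from $K$. Since $A_f\simeq A_g$ implies that $g$ is a twist of $f$, every case contradicts (\textbf{NT}).

\subsubsection{} For each $v\in S\cup\{\infty\}$, fix $m_v$ and $\mu_v$ as in Lemma~\ref{lem:nonsplit}. Choose a Dirichlet character $\xi$ that agrees with each $\mu_v$ on the maximal compact subgroup of $\QQ_v^\times$ and is unramified at the inert primes outside $S$. This is possible because the parity of $\xi$ can be adjusted at a split prime. Choose the split components of $m$ by Lemma~\ref{lem:split}. Put $\mu=\xi|\cdot|^{it}$. For $t$ outside a discrete set, all the $J_v(\mu_v,m_v)$ are non-zero.

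Since $\eps_\ell=1$ at split primes, their local integrals cancel from the identity of Proposition~\ref{prop:cancel}. So do the denominators in \eqref{eq:Phimu}. Apply the functional equation of \cite{GJ} to the two $L$-functions of $\Ad\,\pi_g$. The $\gamma$-factors at split primes cancel as well. We obtain
\begin{equation}\label{eq:E}
E(\xi,it)=-\prod_{v\in S\cup\{\infty\}}
\frac{J_v(\mu_v\eps_v,m_v)\ \gamma(\frac12,\Ad\,\pi_{g,v}\otimes\mu_v^{-1})}
{J_v(\mu_v,m_v)\ \gamma(\frac12,\Ad\,\pi_{g,v}\otimes\eps_v\mu_v^{-1})},
\end{equation}
where $E(\xi,s)$ is the meromorphic continuation of
\[
\prod_{v\notin S\text{ inert}}
\frac{L_v(\frac12+s,\Ad\,\pi_f\otimes\xi)\,L_v(\frac12+s,\Ad\,\pi_g\otimes\xi\eps)}
{L_v(\frac12+s,\Ad\,\pi_f\otimes\xi\eps)\,L_v(\frac12+s,\Ad\,\pi_g\otimes\xi)} .
\]

The right side of \eqref{eq:E} depends on $\xi$ only through its components at $S\cup\{\infty\}$. Choose a prime $\ell\equiv1\pmod{8\prod_{v\in S}v}$ that is not a square modulo $v_0$. It splits in $K$. The quadratic character $\eta$ of conductor $\ell$ is locally trivial at $S\cup\{\infty\}$ and satisfies $\eta(v_0)=-1$. Applying \eqref{eq:E} to both $\xi$ and $\xi\eta$ gives $E(\xi,s)=E(\xi\eta,s)$.

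The coefficient of $v_0^{-s}$ in the Dirichlet series $E(\xi,s)$ is
\[
2\,\xi(v_0)\,v_0^{-3/2}\big(|a_{v_0}(f)|^2-|a_{v_0}(g)|^2\big)\ne0 .
\]
It changes sign when $\xi$ is replaced by $\xi\eta$. This contradiction proves Theorem~\ref{thm:seed}.\qed

\section{\texorpdfstring{$p$}{p}-adic Abel--Jacobi images}\label{sec:AJ}

In this section we take $\ell=p$ in \S\ref{ss:hida}, and relate the weight-two forms $\cL_\chi(F_1,F_2)$ to diagonal cycles. Extensions of coefficient fields are suppressed from the notation.

\subsection{The diagonal class as an extension}

Let $(X,o)$ be a smooth geometrically connected pointed curve, with diagonal $\Delta\subset X\times X$. In \'etale or de Rham cohomology, put
\[
\Pi(X)=H^2\big(X\times X,\ \Delta\cup(o\times X)\cup(X\times o)\big).
\]
There is an exact sequence, functorial in $(X,o)$,
\begin{equation}\label{eq:Pi}
0\longrightarrow H^1(X)\longrightarrow\Pi(X)\longrightarrow H^1(X)^{\otimes2}\xrightarrow{\ \cup\ }H^2(X).
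\end{equation}

\begin{lemma}[cf.\ \cite{DRS}]\label{lem:ext}
If $X$ is proper, the extension of $\ker(\cup)$ by $H^1(X)$ in \'etale cohomology is, up to sign, the restriction of the Abel--Jacobi class of the modified diagonal based at $o$.
\end{lemma}

\begin{proof}
In the derived category of Galois modules, the point $o$ splits $R\Gamma(X)$ as $\QQ_p\oplus H^1[-1]\oplus\QQ_p(-1)[-2]$. Viewed as a correspondence, the small diagonal of $X^3$ induces $\Delta^*:R\Gamma(X^2)\to R\Gamma(X)$. The extension \eqref{eq:Pi} is given by the component $(H^1)^{\otimes2}[-2]\to H^1[-1]$ of this map. The modified diagonal differs from the small one by cycles with a factor $o$, and these do not contribute to that component. For a null-homologous cycle, the component is its Abel--Jacobi class.
\end{proof}

We use the following facts from $p$-adic Hodge theory.
\begin{itemize}
\item[1)] If $X$ is proper over $\QQ_p$, then $\Pi_{\textup{\'et}}(X)$ is potentially semistable, with filtered module $\Pi_\dR(X)$ \cite{Bei}. In particular, the Weil group of $\QQ_p$ acts linearly on $\Pi_\dR(X)\otimes\CC_p$.
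\item[2)] This action comes from the Hyodo--Kato complex and the Hyodo--Kato isomorphism. Both are functorial on smooth dagger varieties \cite{CN}. So the action is also defined for dagger curves, and it commutes with restriction to dagger affinoids.
\item[3)] For the generic fibre of a smooth weak formal scheme over $\ZZ_p$, Hyodo--Kato cohomology is rigid cohomology, and the Hyodo--Kato isomorphism is extension of scalars (see \cite{CN} and \cite[\S8]{Yam}). Hence every geometric Frobenius element acts as $\varphi^*$, for any lift $\varphi$ of Frobenius.
\end{itemize}

\subsection{Restriction to the ordinary locus}

Twisting does not affect the vanishing of $\kappa_\chi^-$. Indeed, multiplication by the locally constant function $\xi\circ\det$ identifies the $\pi$-part of cohomology with the $\pi\otimes\xi$-part. This identification commutes with an open subgroup of $G_\QQ$. It respects the diagonal class, which is a sum over geometric components. Finally, restriction to an open subgroup is injective on cohomology with coefficients of characteristic zero.

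\begin{proposition}\label{prop:AJ}
Assume \textup{(\textbf{NT})}, and let $F_1,F_2$ be as in \S\ref{ss:hida}. For all but finitely many $\chi\in\fX_p$ of finite order, $\kappa_\chi^-=0$ implies $\cL_\chi(F_1,F_2)=0$.
\end{proposition}

\begin{proof}
Choose $n\geq1$ so that $F_{1,\chi}$, $F_2$ and $h_\chi$ have level $Np^n$. Let $X/\QQ_p$ be the model of $X_1(Np^n)$ that classifies embeddings of $\mu_{Np^n}$, and let $o$ be the cusp $\infty$. The same moduli problem defines a smooth curve over $\ZZ_p$ whose special fibre is an affine Igusa curve. The generic fibre of its weak completion is a dagger affinoid $Y\subset X$ containing $o$. The quotient by the canonical subgroup gives a Frobenius lift $\varphi$ on $Y$, which acts by $q\mapsto q^p$. On differentials we have $U_p\varphi^*=p$. So $U_p$ is invertible on the finite-dimensional space $H^1_\dR(Y)$.

Let $\varpi_1,\varpi_2$ be the differentials attached to $F_{1,\chi}$ and $F_2$. The $2$-form $\varpi_1\boxtimes\varpi_2$ defines a class $w\in\mathrm{Fil}^2\Pi_\dR(X)$ that lifts $\varpi_1\otimes\varpi_2$. Since $U_p\varpi_1=0$, the form $\varpi_1$ has a primitive $P$ on $Y$. We normalize it by $P(o)=0$, so that its $q$-expansion is $d^{-1}F_{1,\chi}$. Then $P\boxtimes\varpi_2$ is a primitive of $\varpi_1\boxtimes\varpi_2$. It vanishes on both axes and restricts to $P\varpi_2$ on the diagonal. Therefore
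\begin{equation}\label{eq:w}
w|_Y=\pm[P\varpi_2]\in H^1_\dR(Y)\subset\Pi_\dR(Y).
\end{equation}

Define $\lambda$ on $\Omega^1(Y)$ by applying $e$, then the $h_\chi$-isotypic projector, and then an arbitrary linear form. Since $ed=0$, it factors through $H^1_\dR(Y)$. We must show that $\lambda(P\varpi_2)=0$. Note that $\lambda\varphi^*=c\lambda$, where $c=p/a_p(h_\chi)$ has valuation one.

Let $H_1,H_2,H_3\subset H^1_{\textup{\'et}}(X)$ be the isotypic parts for $F_{1,\chi}$, $F_2$ and $h_\chi$. We have $H_3=H_3^+\oplus H_3^-$, with Hodge--Tate weights $0$ and $-1$, and hence with Frobenius slopes $0$ and $1$. By Hecke and Frobenius equivariance, the restriction of $\lambda$ to $H^1_\dR(X)$ factors through $\mathbb D_\dR(H_3^-)$.

By (\textbf{NT}), the cup product vanishes on $H_1\otimes H_2$. Let $\Pi'\subset\Pi(X)$ be the preimage of this space. Suppose that $\kappa_\chi^-=0$. By Lemma~\ref{lem:ext}, the projection $H^1(X)\to H_3^-$ extends to a $G_{\QQ_p}$-equivariant map $r:\Pi'\to H_3^-$. Since $\mathrm{Fil}^2\mathbb D_\dR(H_3^-)=0$, we have $r(w)=0$.

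The Weil representation of $H_1\otimes H_2$ is a sum of copies of a fixed four-dimensional representation, twisted by $\nu_\chi^{\pm1}$. An open subgroup of inertia acts trivially on the fixed representation. For all but finitely many $\chi$, the character $\nu_\chi$ takes at least five values on that subgroup. We can then choose a geometric Frobenius element $\mathrm{Fr}$ whose characteristic polynomial $Q$ on $H_1\otimes H_2$ satisfies $Q(c)\ne0$.

Now $Q(\mathrm{Fr})w$ lies in $H^1_\dR(X)$ and is killed by $r$. It is therefore killed by $\lambda$. Restricting to $Y$ and using \eqref{eq:w}, we get
\[
0=\lambda\big(Q(\mathrm{Fr})w\big)=\pm\,Q(c)\,\lambda(P\varpi_2).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}\label{ss:proofA}

By Theorem~\ref{thm:seed} and Proposition~\ref{prop:spread}, there is $\chi_1\in\fX_p^+$ with $\cP_{\chi_1}\ne0$. After a twist, Lemma~\ref{lem:interp}(ii) gives $F_1,F_2$ with $\cL_{\chi_1}(F_1,F_2)\ne0$. By Lemma~\ref{lem:interp}(i), we have $\cL_\chi(F_1,F_2)\ne0$ for all but finitely many $\chi\in\fX_p$ of finite order. Proposition~\ref{prop:AJ} completes the proof.\qed

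\section{Arithmetic applications}

We now work in the setting of \cite[\S\S3--5]{ABCL}, under the hypotheses of Theorem~\ref{thmB}. The hypotheses (\textbf{NT}) and (\textbf{NS}) are unchanged by passing to contragredients and by twists of $p$-power conductor. We may therefore label the three representations as in \S\ref{ss:classes}.

\subsection{The classes at finite layers}

Let $z_n\in H^1(K[p^n],M)$ be the class $z_{n,1}$ of \cite{ABCL}. Here $K[p^n]$ is the layer of degree $p^{n-1}$. For $\chi$ of exact order $p^{n-1}$, let $z_n(\chi)\in H^1(\QQ,V_\chi)$ be its $\chi$-component.

Put $\eta=\ba(p)$, $\mathbf w=\left(\begin{smallmatrix}&1\\-1&\end{smallmatrix}\right)$ and $(u_1,u_2,u_3)=(1,\bn(1),\mathbf w)$. Let $U_n\subset\GL_2(\ZZ_p)$ be the group of matrices congruent to some $\left(\begin{smallmatrix}a&*\\0&a\end{smallmatrix}\right)$ modulo $p^n$. The cycle that defines $z_n$ is the translate of the diagonal by $(u_i\eta^n)_i$ \cite[\S2.3]{ABCL}. Hence, for $n\ge2$, the class $z_n(\chi)$ is a non-zero multiple of
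\begin{equation}\label{eq:zn}
\kappa_\chi\big(v^p\otimes u_1\eta^nv_1\otimes u_2\eta^nv_2\otimes u_3\eta^nv_3\big).
\end{equation}
Here $v^p$ is the vector of (\textbf{TV}), and the $v_i$ are non-zero $U_n$-fixed vectors in unitary principal series. The vector $v_2$ is spherical. The vectors $v_1$ and $v_3$ are ordinary eigenvectors of the Hecke operator $\mathrm U_p$. The group $\ba(\ZZ_p^\times)$ acts on $v_1$ by a character of conductor dividing $p$, and on $v_3$ by a character of conductor $p^n$.

\begin{lemma}\label{lem:testp}
A non-zero invariant trilinear form $\mathbf l$ at $p$ does not vanish on $\bigotimes_iu_i\eta^nv_i$.
\end{lemma}

\begin{proof}
For $d\equiv1\pmod{p^{n-1}}$, the element $\ba(d)$ fixes $u_1\eta^nv_1$ and $u_2\eta^{n-1}v_2$. For some such $d$, it multiplies $u_3\eta^nv_3$ by a scalar different from $1$. So the value of $\mathbf l$ would be zero if $v_2$ were replaced by $\eta^{-1}v_2$. We may therefore replace $v_2$ by a $p$-stabilization $v_2-c\,\eta^{-1}v_2$.

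Now each $v_i$ is a $\mathrm U_p$-eigenvector with non-zero eigenvalue. In a suitable induced model, it is the function supported on $B\mathbf w\mathbf N(\ZZ_p)$, where $B$ is the Borel subgroup. The triple tensor product consists of sections of a line bundle on $\mathbb P^1(\QQ_p)^3$. The non-open orbits carry no invariant linear form. Indeed, their stabilizers are the diagonal torus and $B$. These act on the fibre with absolute value $\delta_B^{1/2}$ and $\delta_B^{3/2}$, whereas $1$ and $\delta_B$ would be needed. So, on sections supported in the open orbit, $\mathbf l$ is a non-zero multiple of integration over $\mathrm{PGL}_2(\QQ_p)$ (cf.\ \cite{Pra}).

The support of $u_i\eta^nv_i$ is the disc of radius $p^{-n}$ about $B\mathbf wu_i^{-1}$. These three points are distinct modulo $p$. Hence the support of the tensor product is a single orbit of the principal congruence subgroup of level $p^n$, inside the open orbit. That subgroup fixes the tensor product, because the $v_i$ are $U_n$-fixed. The integral is therefore non-zero.
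\end{proof}

\begin{proposition}\label{prop:zn}
We have $\res_{\overline\fp}\,z_n(\chi)\ne0$ for all but finitely many $\chi$.
\end{proposition}

\begin{proof}
At $\overline\fp$, the Hodge--Tate weights of $M$ are $(1,0,0,-1)$ \cite[\S\S5.1--5.2]{ABCL}. So localization at $\overline\fp$ is the projection to $H^1(\QQ_p,V_\chi^-)$. Local invariant trilinear forms are unique up to scalars \cite{Pra}. Hence $\kappa_\chi^-$ is the product of the local forms with a single cohomology class. Now apply Theorem~\ref{thmA}, (\textbf{TV}) and Lemma~\ref{lem:testp} to \eqref{eq:zn}.
\end{proof}

\begin{remark}\label{rem:TV}
Suppose that $\gcd(N_f,N_g,N_\psi)=1$. At each prime $v\ne p$ dividing $N_fN_gN_\psi$, one of the three representations is unramified. In the other two, take the vectors $1_{\ZZ_v^\times}$, which correspond to the $v$-depleted newforms. Let $v^r$ be a common level for them. In the unramified representation, take the image of a $v$-stabilized newvector under the Atkin--Lehner operator of level $v^r$. On vectors of level $v^r$, pairing with it is a non-zero multiple of a linear form $\lambda$ as in Lemma~\ref{lem:kirillov}. By that lemma, this triple is a test vector for every $\chi$. It is obtained from the newforms by degeneracy maps with coefficients in $\Lambda$. At the remaining primes, spherical vectors are test vectors \cite{Pra}. So \textup{(\textbf{TV})} holds for this choice.
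\end{remark}

\subsection{Proof of Theorem~\ref{thmB}}\label{ss:proofB}

Let $\mathbb T=\mathscr F^+M$ be the rank-two $G_{K_{\overline\fp}}$-stable sublattice defined by the ordinary filtration of $f$. Put $y^\bullet=\res_{\overline\fp}\,z^\bullet$. We use two results of \cite{ABCL}. By \S5.2 of that paper, both $y^\bullet$ lie in $H^1(K_{\overline\fp},\mathbb T\otimes\Lambda)$. By its Theorem C, the class $z_n(\chi)$ is a linear combination of $z^\sharp(\chi)$ and $z^\flat(\chi)$.

Suppose that $y^\sharp$ and $y^\flat$ are linearly dependent. Then there are a class $y\in H^1(K_{\overline\fp},\mathbb T\otimes\Lambda)$ and a non-zero $c\in\Lambda$ such that $cy^\sharp$ and $cy^\flat$ lie in $\Lambda y$. By Proposition~\ref{prop:zn}, for all but finitely many $\chi$, the class $y(\chi)$ is non-zero and proportional to $\res_{\overline\fp}\,z_n(\chi)$.

The latter class comes from an algebraic cycle, so it lies in $H^1_g$ \cite{NN}. As $\mathbb D_\dR$ is exact on de Rham representations, this remains true when it is viewed with coefficients in the twist of $\mathbb T$. For these twists $H^1_g=H^1_f$, since they are potentially crystalline and pure of weight $-1$. After multiplying $y$ by a non-zero element of $\Lambda$, we may thus assume that $y(\chi)\in H^1_f$ for every $\chi$ of finite order. In other words, $y$ is a norm-compatible system of classes in $H^1_f$.

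Over a finite extension $F$ of $K_{\overline\fp}$, the lattice $\mathbb T$ is crystalline with Hodge--Tate weights $0$ and $1$. It is therefore the Tate module of a $p$-divisible group. Its dual $\mathcal G$ is connected, because $g$ is non-ordinary. The anticyclotomic tower gives a ramified $\ZZ_p$-extension $F_\infty=\bigcup F_n$ of $F$. The theorem of Coates and Greenberg on formal groups over deeply ramified fields \cite{CG} states that
\[
H^1(F_\infty,\mathcal G[p^\infty])=\mathcal G(\cO_{F_\infty})\otimes\QQ_p/\ZZ_p .
\]
By Tate duality, $\varprojlim H^1_f(F_n,\mathbb T)=0$. Hence $y$ is killed by $[F:K_{\overline\fp}]$. This contradicts $y(\chi)\ne0$.\qed

\subsection{Proof of Theorem~\ref{thmC}}\label{ss:proofC}

The hypothesis $(\mathbf{BI})$ includes the absolute irreducibility of the residual representation of $M$. This implies both $(\mathbf H^0)$ and (\textbf{NT}). By Theorem~\ref{thmB}, neither $z^\bullet$ is $\Lambda$-torsion. Under $a_p(g)=0$, $(\mathbf H^0_-)$ and $(\mathbf{BI})$, \cite[Theorem D]{ABCL} states that this property implies that both modules have rank one and that the displayed inclusion holds. The ideal on the right is non-zero because $z^\bullet$ is a non-torsion element of a module of rank one.\qed

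\end{document}
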